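# Obviously Strategy-Proof Auctions with a Doubly Logarithmic Welfare Ratio

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how much welfare obviously strategy-proof mechanisms can guarantee when $n$ single-parameter bidders have independent values with known distributions and the feasibility constraint is an arbitrary downward-closed family. The optimal approximation ratio is
$$\Theta\!\left(\frac{\log\log n}{\log\log\log n}\right).$$
The best guarantee previously known was $O(\log n/\log\log n)$, obtained by ascending clock auctions. Our upper bound is attained by the better of two deterministic mechanisms: a sealed auction in which each bidder sends one bit, and a descending auction that pays bidders to forgo the service. The lower bound holds for identically distributed values, randomized mechanisms and arbitrary payments.

## 1. Introduction

An auction is of little use if its participants cannot tell how to bid in it. Li (2017) formalized this concern. He called a mechanism *obviously strategy-proof* (OSP) if, at every move, the worst outcome of following the recommended strategy is at least as good as the best outcome of leaving it. This paper asks how much welfare the requirement costs.

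We consider the standard single-parameter setting. Each bidder has a private value for a service, and a downward-closed family specifies which sets of bidders can be served together. The VCG mechanism is efficient in this setting, but in general it is not OSP.

The known positive results for general constraints use ascending clock auctions, and the power of these auctions is now well understood. OSP mechanisms form a larger class. A clock may also descend, offering a bidder less and less money for giving up the service, as in the U.S. incentive auction for television spectrum (Milgrom & Segal, 2020). Different bidders may even face clocks that run in different directions. To our knowledge, the optimal ratio of this full class, given priors or randomization, was known only to lie between a constant and $O(\log n/\log\log n)$. We close the gap for independent priors.

Our starting point is the analysis of one-bit auctions by Blumrosen, Nisan, and Segal (2007). They used the linearity of welfare in each bidder's value to show that a bidder should compare his value with a threshold, and that the auctioneer should allocate according to conditional expectations. They found that identical bidders should receive different thresholds. They also noted that their optimal one-bit auction for a single item can be read either as a sealed auction or as a sequence of offers computed by a recursion. Under general constraints these two readings lead to very different mechanisms. We show that one of the two always performs well.

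Our results are as follows.

- **An exponential improvement.** In every environment, either a sealed one-bit auction or a descending buy-back auction has ratio $O(\log\log n/\log\log\log n)$. Both are deterministic, OSP and ex-post individually rational. The bound remains true if $n$ is replaced by the size $r$ of a largest feasible set, or by $\log k$, where $k$ is the number of maximal feasible sets.

- **No OSP mechanism does better.** There are environments with i.i.d. values in which every randomized OSP mechanism has ratio $\Omega(\log\log n/\log\log\log n)$. In particular, no constant ratio is possible, with or without a prior.

- **The direction of the clock can be chosen in advance.** The lower bound covers mechanisms that interleave ascending and descending questions adaptively. In the worst case, this freedom gains only a constant factor over selecting one of our two formats before the bidding starts.

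The buy-back auction pays bidders who are not served. Li's definition permits this, but our upper bound does not apply to a designer who cannot make such payments. We also make no claim about the time needed to compute the mechanisms.

The next example shows how the two formats differ.

**Example 1.** *There are $h^h$ disjoint groups of $h$ bidders, and the served bidders must all belong to one group. Each value is $1$ with probability $1/h$ and $0$ otherwise. With probability at least $1-1/e$, some group has total value $h$. A sealed auction that asks everybody whether he would pay $1$ is efficient. A buy-back auction must serve the first bidder who refuses its money. This fixes the group, so its expected welfare is at most $2$. (The instance is due to Babaioff, Immorlica, & Kleinberg, 2007.)*

*Now suppose that only one bidder can be served, and that the values come from a long finite list. A buy-back auction that moves down the list is efficient, whereas one bit per bidder cannot in general identify the highest value.*

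*Thus the sealed auction can postpone its decision but sees each bidder at only one price. The buy-back auction can try many prices but must commit as it goes.*

The closest earlier work concerns ascending clocks. Dütting, Gkatzelis, and Roughgarden (2017) proved a nearly logarithmic lower bound for deterministic prior-free clock auctions, and Christodoulou, Gkatzelis, and Schoepflin (2022) gave an $O(\log n)$ upper bound. Feldman, Gkatzelis, Gravin, and Schoepflin (2022) obtained $O(\log\log k)$ with either priors or randomization. Their single-price clock auctions are our sealed one-bit auctions. The recent preprint *Tight Approximation Bounds for Clock Auctions* (2026) proves a lower bound of $\Omega(\log\log k/\log\log\log k)$ for clock auctions with a prior. It also shows that the optimal randomized prior-free ratio is $\Theta(\log n/\log\log n)$.

For the full OSP class, Ferraioli, Penna, and Ventre (2021) proved a lower bound of $\Omega(\sqrt{\log n})$ for deterministic prior-free mechanisms. Their instance has $k=2$, so it admits a constant ratio once priors or randomization are allowed. Ron and Schoepflin (2025) proved constant lower bounds for randomized OSP mechanisms in multi-parameter auctions.

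Our proofs borrow several tools: the minimal fragments of Park and Pham (2024), in the truncated form of Bednorz, Martynek, and Meller (2022); fingerprints and containers (Balogh, Morris, & Samotij, 2015; Saxton & Thomason, 2015); and sample compression (Littlestone & Warmuth, 1986). Classifying elements by the damage they do to a potential appears in the work of Rubinstein (2016). Rubinstein and Singla (2026) show the importance of deciding on large values first, for both algorithms and lower bounds.

Section 2 sets up the model. Section 3 proves the upper bound and Section 4 the lower bound. Section 5 lists open questions, and Appendix A contains two deferred proofs.

## 2. The Model

### 2.1 Bidders and Mechanisms

An *environment* consists of $n$ bidders with independent values $v_i\ge0$ of finite mean, and a nonempty downward-closed family $\mathcal F$ of feasible sets of bidders. The designer knows $\mathcal F$ and the distributions. A bidder's utility is $v_i$ if he is served and $0$ otherwise, minus his payment.

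**Definition 1.** *A deterministic mechanism is a finite game tree, together with a strategy for each value of each bidder. Every leaf specifies a feasible set and payments of arbitrary sign.*

*The mechanism is OSP if the following holds for each bidder $i$, each value $v_i$, and each node of $i$ that can be reached when he follows his strategy. His smallest utility at a leaf below that node that is consistent with his strategy is at least his largest utility at a leaf that follows a different action at that node.*

*A randomized OSP mechanism is a lottery over deterministic OSP mechanisms.*

Assuming perfect information loses nothing, because revealing the history only shrinks the two sets of leaves being compared.

**Definition 2.** *In a sealed one-bit auction, each bidder $i$ accepts or declines a price $t_i$ that is fixed in advance. A feasible set of accepting bidders is then served at these prices, and the others pay nothing. A bidder's strategy is to accept if and only if $v_i\ge t_i$.*

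**Definition 3.** *In a buy-back auction, the auctioneer adaptively offers bidders nonnegative sums of money for forgoing the service. The offers to each bidder decrease over time. A bidder who refuses an offer is served for free, and an offer is made only if a refusal would keep the served set feasible. A bidder who never refuses is not served, and receives his last offer, if there was one. A bidder's strategy is to refuse an offer $b$ if and only if $v_i\ge b$.*

Both formats are ex-post individually rational, and both are OSP. In the sealed auction, declining yields $0$ and accepting yields $0$ or $v_i-t_i$. In the buy-back auction, refusing yields exactly $v_i$. If $b\le v_i$, no continuation yields more. If $b>v_i$, every continuation consistent with the strategy yields at least $v_i$.

### 2.2 Welfare Criteria

For a nonnegative vector $y$, let $f(y)=\max_{S\in\mathcal F}\sum_{i\in S}y_i$. Let $\mathrm{OPT}=\mathbb E f(v)$. The *ratio* of a mechanism is $\mathrm{OPT}$ divided by the expected total value of the bidders it serves. We write $\mathrm{SB}$ and $\mathrm{BB}$ for the suprema of the expected welfare of sealed one-bit auctions and of buy-back auctions. Randomization does not increase these quantities, since the coins can be fixed.

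Let $r$ be the size of a largest feasible set and $k$ the number of maximal feasible sets. Put
$$\psi(m)=\frac{\ln\ln m}{\ln\ln\ln m}\quad(m\ge100),$$
and $\psi(m)=\psi(100)$ for smaller $m$. All constants hidden in asymptotic notation are absolute.

## 3. Asymptotically Optimal Mechanisms

We divide the values into $L=O(\log n)$ scales. Section 3.1 handles the highest $O(\log L)$ scales with a sealed auction alone. Section 3.2 contains the main argument, which handles the remaining scales. Section 3.3 combines them.

### 3.1 One Bit for a Short Range of Values

The first lemma applies the approach of Blumrosen et al. (2007) directly: we stagger the thresholds and allocate by conditional expectations.

**Lemma 3.1.** *Let $b>0$, let $\rho\ge2$ be an integer, and let $u_i=v_i\mathbf 1[b\le v_i<b\rho^\rho]$. Then $\mathbb Ef(u)\le\rho\cdot\mathrm{SB}$.*

*Proof.* Draw the prices $t_i$ independently and uniformly from $\{b,b\rho,\dots,b\rho^{\rho-1}\}$. Let $w_i$ be the conditional expectation of $v_i$ given the price and the answer if $i$ accepts, and $0$ if he declines. Serving a feasible set of accepting bidders that maximizes $\sum w_i$ gives expected welfare $\mathbb Ef(w)$.

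We show that for every $c\ge0$,
$$\mathbb E(w_i-c)_+\ \ge\ \mathbb E(u_i/\rho-c)_+ .$$
The right side vanishes if $c\ge b\rho^{\rho-1}$. Otherwise, let $t$ be the smallest of the prices that is at least $c$. Either $t=b$ or $t<\rho c$, so $u_i>\rho c$ implies $v_i\ge t$. Hence
$$\mathbb E(w_i-c)_+\ge\tfrac1\rho\,\mathbb E\big[(v_i-c)\mathbf 1[v_i\ge t]\big]\ge\tfrac1\rho\,\mathbb E(u_i-\rho c)_+ .$$

As a function of $y_i$ alone, $f(y)$ is either constant or a constant plus $(y_i-c)_+$ for some $c\ge0$. By independence, we may therefore replace each $w_i$ in turn by $u_i/\rho$ without increasing the expectation of $f$. □

### 3.2 Thinning versus Online Selection

Consider a finite set $E$, partitioned into *levels* $E_1,\dots,E_L$, where $L\ge4$. An element $e\in E_j$ has weight $x(e)=x_j$, where $x_j=x_0\,16^{-j}$. We are given a downward-closed family of *admissible* subsets of $E$, each with at most $32^L$ elements. Let $g(Z)$ be the largest weight of an admissible subset of $Z$.

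Each element has a probability $p_e\in(0,\frac12]$. The random set $R$ contains each $e$ independently with probability $p_e$. The *thinned* set $Y$ contains each $e$ independently with probability $p_e/L$. Put
$$G=\mathbb E\,g(R),\qquad H=\mathbb E\,g(Y).$$

Number the elements $1,\dots,|E|$ in order of non-increasing weight. An *online policy* learns in this order whether each element is in $R$, and decides immediately whether to select it. The selected set must remain admissible. Let $V$ be the largest expected weight of an online policy.

A sealed auction that guesses each bidder's scale will earn $H$, and a buy-back auction will earn $V$. The next theorem says that these cannot both be small.

**Theorem 3.2.** $\displaystyle G\le O\!\Big(\frac{\ln L}{\ln\ln L}\Big)(H+V)+O(L^4)\,x_0.$

The proof has four steps. First, if $V$ is small, each admissible set is covered by a light *fingerprint* and by a *container* that the fingerprint determines. Second, if $H$ is small, most of each admissible set is made of pieces from a short list. Third, we apply both facts to a small random sample of the optimal set, and show that the container of the sample covers most of the optimal set. Finally, the list allows so few containers that $R$ cannot be very heavy in any of them.

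*Proof.* For $X\subseteq E$, write $X_j=X\cap E_j$ and $X_{\le j}=X_1\cup\dots\cup X_j$. Let $x(X)$ be the weight of $X$, let $p(X)=\sum_{e\in X}p_e$, and for a number $c$ let $(cp)^X=\prod_{e\in X}cp_e$. Since the weights decrease geometrically,
$$\sum_j x_j\,|X_{\le j}|\le2x(X).\tag{1}$$

**Claim 3.3. (Containers)** *One can assign to every admissible set $C$ a set $P(C)\subseteq E$, and to every admissible set $T$ a subset $C(T)\subseteq T$, so that for $C=C(T)$,*
$$T\subseteq C\cup P(C),\qquad x(C)+\sum_{e\in P(C)}p_e\,x(e)\le2V.$$
*Moreover, $P(C)_j$ depends only on $C_{\le j}$, and $C(T)_{\le j}$ depends only on $T_{\le j}$.*

*Proof.* Let $V_e(D)$ be the optimal expected weight collected from element $e$ onwards, when the set $D$ of earlier elements has been selected. Let $\tau_e(D)=V_{e+1}(D)-V_{e+1}(D\cup\{e\})$ if $D\cup\{e\}$ is admissible, and $\tau_e(D)=\infty$ otherwise. Then $V_1(\emptyset)=V$, $V_{|E|+1}=0$, and
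$$V_e(D)=V_{e+1}(D)+p_e\big(x(e)-\tau_e(D)\big)_+ .$$
Let $C^{<e}$ be the part of $C$ that precedes $e$, and define
$$P(C)=\{e:\ \tau_e(C^{<e})\le x(e)/2\}.$$
To construct $C=C(T)$, scan the elements in order. Add $e$ to $C$ if $e\in T$ and $\tau_e(C^{<e})>x(e)/2$. This gives the covering property and both dependence properties.

During the scan, $V_e(C^{<e})$ falls from $V$ to $0$ and never rises. It falls by at least $x(e)/2$ at each $e\in C$, and by at least $p_ex(e)/2$ at each $e\in P(C)$. These two sets are disjoint, and the inequality follows. □

The *foot* of a nonempty set $W$ is $W_j$ for the largest $j$ with $W_j\ne\emptyset$.

**Claim 3.4. (Witnesses)** *There is a family $\mathcal W$ of nonempty subsets of $E$ with the following properties.*

1. $\sum_{W\in\mathcal W}\big(p/(4L)\big)^W\le e^{O(L^2)}$.
2. *The foot of each $W\in\mathcal W$ has at least $|W|/2$ elements.*
3. *Every admissible $J$ with $x(J)>6H$ contains some $W\in\mathcal W$ whose foot $W_j$ has at least $|J_j|/3$ elements.*

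The proof is in Appendix A.1.

We now define the sample. Put
$$\ell=\ln(4L),\qquad\lambda=\ln\ell,\qquad t=\frac{\lambda}{16\ell}.$$
Let $S\subseteq R$ be an admissible set of weight $g(R)$. Let $A$ contain each element of $S$ independently with probability $t$.

Start with $J=A$. As long as $x(J)>6H$, take a witness $W\subseteq J$ as in Claim 3.4 and delete its foot from $J$. The rest of $W$ stays in $J$. Let $T$ be the union of the deleted feet, let $C=C(T)$, and let $P=P(C)$. Then
$$C\subseteq T\subseteq A\subseteq S\subseteq R,\qquad x(A\setminus T)\le6H,\qquad\mathbb E\,x(T)\le tG.\tag{2}$$
A deletion at level $j$ removes at least a third of $J_j$. Each level therefore has at most $1+\log_{3/2}32^L\le9L$ deletions.

**Claim 3.5. (The container covers most of the optimum)**
$$\mathbb E\,x\big(S\setminus(C\cup P)\big)\le\frac{12H+24V}{t}+\frac G4 .$$

*Proof.* Fix $R$, $S$ and $j$. For $D\subseteq S_{\le j}$, let $Q(D)=S_j\setminus(D\cup P(D))$. Consider
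$$\Phi=\sum_{D\subseteq S_{\le j}}16^{-|D|}\,\mathbf 1[D\subseteq A]\,\exp\!\Big(\tfrac t2|Q(D)|-|A\cap Q(D)|\Big).$$
The sets $D$ and $Q(D)$ are disjoint, and $1-t+t/e\le e^{-t/2}$. Taking the expectation over $A$,
$$\mathbb E\,\Phi\le\sum_D(t/16)^{|D|}\le\exp\big(t|S_{\le j}|/16\big).$$
The sum $\Phi$ is at least its term for $D=C_{\le j}$. For this term, $Q(D)=S_j\setminus(C\cup P)$ and $A\cap Q(D)\subseteq A_j\setminus T$. We take logarithms, apply Jensen's inequality and average over $R$. Since $\ln16<3$,
$$\tfrac t2\,\mathbb E|S_j\setminus(C\cup P)|\le\mathbb E|A_j\setminus T|+3\,\mathbb E|C_{\le j}|+\tfrac t{16}\,\mathbb E|S_{\le j}|.$$
Multiply by $x_j$ and sum over $j$. By (1), (2) and $x(C)\le2V$, the right side becomes at most $6H+12V+tG/8$. □

**Claim 3.6. (The container holds little of $R$)**
$$\mathbb E\,x\big((R\cap P)\setminus T\big)\le\frac{2\ell}{\lambda}V+\frac G4+O(L^4)\,x_0 .$$

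*Proof.* Let $\gamma=(4L)^{-2}$. For each level $h$, consider the witnesses $W\in\mathcal W$ whose foot is $W_h$ and which satisfy $W_{\le h-1}\subseteq R$. Let $\mathcal U_h$ be the family of their feet. Let $\mathcal T_h$ be the family of unions of at most $9L$ pairwise disjoint members of $\mathcal U_h$, including the empty union. Both families are determined by $R_{\le h-1}$, and $T_h\in\mathcal T_h$. Put
$$M_h=\sum_{U\in\mathcal U_h}(\gamma p)^U,\qquad Z_h=\sum_{U\in\mathcal T_h}(\gamma p)^U .$$
By parts 1 and 2 of Claim 3.4,
$$\mathbb EM_h\le\sum_{W\in\mathcal W}p^W\gamma^{|W|/2}\le e^{O(L^2)}.$$
Also $1\le Z_h\le(1+M_h)^{9L}$. Jensen's inequality gives $\mathbb E\ln Z_h=O(L^3)$.

Fix $j$. Consider tuples $\mathbf U=(U^1,\dots,U^j)\in\mathcal T_1\times\dots\times\mathcal T_j$ whose union $U$ is admissible, and let $P^{\mathbf U}=P(C(U))_j$. Define
$$\Xi=\sum_{\mathbf U}\ \prod_{h\le j}\frac{\gamma^{|U^h|}\,\mathbf 1[U^h\subseteq R]}{Z_h}\ \cdot\ \exp\!\Big(\lambda\,|(R\cap P^{\mathbf U})\setminus U^j|-\ell\,p(P^{\mathbf U})\Big).$$

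We check that $\mathbb E\,\Xi\le1$. Condition on $R_{\le j-1}$. This fixes the range of the sum and $Z_1,\dots,Z_j$. For each tuple, the exponential factor is independent of the event $U^j\subseteq R$. Its expectation is at most $1$, because $e^\lambda=\ell$. We may therefore drop that factor, and then drop the admissibility restriction. The sum over $U^j$ now has conditional expectation $\sum_{U^j}(\gamma p)^{U^j}/Z_j=1$. The same computation removes levels $j-1,\dots,1$ in turn.

The sum $\Xi$ is at least its term for $\mathbf U=(T_1,\dots,T_j)$. For this term $P^{\mathbf U}=P_j$, by Claim 3.3. Since $\mathbb E\ln\Xi\le0$ and $\ln(1/\gamma)=2\ell$,
$$\lambda\,\mathbb E|(R\cap P_j)\setminus T|\le\ell\,\mathbb E\,p(P_j)+2\ell\,\mathbb E|T_{\le j}|+O(L^4).$$
Multiply by $x_j$ and sum over $j$. By Claim 3.3, (1) and (2), the right side becomes at most $2\ell V+4\ell tG+O(L^4)x_0$. Finally, $4\ell t=\lambda/4$ and $\lambda\ge1$. □

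The set $S$ is covered by the three sets $S\setminus(C\cup P)$, $(R\cap P)\setminus T$ and $T$. Claims 3.5 and 3.6, together with (2), give
$$G\le\frac{12H+24V}{t}+\frac{2\ell}{\lambda}V+\Big(\frac12+t\Big)G+O(L^4)x_0 .$$
Since $t\le1/16$ and $1/t=16\ell/\lambda=O(\ln L/\ln\ln L)$, the theorem follows. □

### 3.3 The Upper Bound

**Theorem 3.7.** *Every environment has a deterministic sealed one-bit auction or a deterministic buy-back auction with ratio $O(\psi(m))$, where $m=\min\{r,\,1+\ln k\}\le n$.*

*Proof.* Discard the bidders who belong to no feasible set, and assume $\mathrm{OPT}>0$. Let $L=\max\{L_0,\lceil\log_2m\rceil\}$ for a large absolute constant $L_0$. Put $x_0=\mathrm{OPT}/L^5$ and $x_j=x_016^{-j}$.

We split the values into four ranges. For each range, let $u$ be the vector obtained from $v$ by setting to zero all values outside that range. Since $f$ is subadditive, $\mathrm{OPT}$ is at most the sum of the four quantities $\mathbb Ef(u)$.

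*Case 1: values at least $2\,\mathrm{OPT}$.* Offer everybody the price $2\,\mathrm{OPT}$, and serve an accepting bidder if there is one. By Markov's inequality, with probability at least $\frac12$ no bidder other than $i$ accepts. This event is independent of $v_i$. Hence $\mathbb Ef(u)\le\sum_i\mathbb Eu_i\le2\,\mathrm{SB}$.

*Case 2: values in $[x_0,2\,\mathrm{OPT})$.* Apply Lemma 3.1 with the least $\rho$ such that $\rho^\rho\ge2L^5$. This gives $\mathbb Ef(u)\le O(\ln L/\ln\ln L)\,\mathrm{SB}$.

*Case 3: values below $x_L$.* If $r\le2^L$, then $f(u)\le rx_L\le x_0$. Otherwise $\ln k\le2^L$. Any fixed feasible set $S$ can be served at price zero, and $e^y\le1+2y$ on $[0,1]$. Therefore
$$\mathbb E\exp\Big(\sum_{i\in S}u_i/x_L\Big)\le\exp(2\,\mathrm{SB}/x_L).$$
Summing over the $k$ maximal sets and applying Jensen's inequality, we get $\mathbb Ef(u)\le2\,\mathrm{SB}+x_L\ln k\le2\,\mathrm{SB}+x_0$.

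*Case 4: values in $[x_L,x_0)$.* Let $f'$ be defined like $f$, but using only feasible sets of at most $32^L$ bidders. If $f(u)\ne f'(u)$, then $f(u)\ge32^Lx_L=2^Lx_0$.

Setting $u_i$ to zero lowers $f(u)$ by at most $u_i$, and does not lower it if $i$ lies outside a given optimal set. The Efron–Stein inequality thus gives $\operatorname{Var}f(u)\le x_0\,\mathbb Ef(u)$, so $\mathbb E[f(u)^2]\le2\,\mathrm{OPT}^2$. It follows that
$$\mathbb Ef(u)\le\mathbb Ef'(u)+2L^52^{-L}\,\mathrm{OPT}.$$

For every bidder $i$ and every $j\in\{1,\dots,L\}$, create an element $e=(i,j)$ at level $j$ with
$$p_e=\tfrac12\Pr[x_j\le v_i<x_{j-1}].$$
Omit the elements with $p_e=0$. A set of elements is admissible if it has at most $32^L$ members and they belong to distinct bidders who form a feasible set. We compare the three quantities of Theorem 3.2 with the auction problem.

- *$G\ge\mathbb Ef'(u)/64$.* The heaviest element of bidder $i$ in $R$ is $e=(i,j)$ with probability at least $p_e/2$. Its weight therefore stochastically dominates the variable obtained by rounding $u_i$ down to a level and retaining it with probability $\frac14$. Rounding loses at most a factor of $16$, and retaining loses at most a factor of $4$.

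- *$H\le\mathrm{SB}$.* Give each bidder an independent uniform price from $\{x_1,\dots,x_L\}$, and serve a feasible set of accepting bidders with the largest total price. Bidder $i$ is offered $x_j$ and accepts it with probability at least $p_{(i,j)}/L$. His accepted price, taken as zero if he declines, therefore stochastically dominates the weight of his heaviest element in $Y$.

- *$V\le\mathrm{BB}$.* We simulate an optimal online policy. Suppose that the policy would select $e=(i,j)$ if it were present. Then $i$ can be added to the served set. All that is known about $v_i$ is that it lies below his earlier offers, if any, and these were at least $x_{j-1}$. So he would refuse the offer $x_j$ with conditional probability $q\ge p_e$. Make this offer with probability $p_e/q$, and treat a refusal as the selection of $e$. The selected set has the same distribution as under the policy, and each served bidder has value at least the weight of his element.

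Theorem 3.2 now gives $\mathbb Ef(u)\le O(\ln L/\ln\ln L)(\mathrm{SB}+\mathrm{BB})+O(1/L)\,\mathrm{OPT}$.

Adding the four cases,
$$\mathrm{OPT}\le O\Big(\frac{\ln L}{\ln\ln L}\Big)(\mathrm{SB}+\mathrm{BB})+O(1/L)\,\mathrm{OPT}.$$
For large $L_0$ the last term is at most $\mathrm{OPT}/2$. Since $\ln L/\ln\ln L=O(\psi(m))$, the theorem follows. □

## 4. A Matching Lower Bound

### 4.1 What an OSP Mechanism Can Ask

Suppose that the values come from a finite set. A *two-way procedure* maintains an interval of possible values for each bidder, initially the whole set. In each step it picks a bidder whose interval has at least two values, and asks one of two questions.

- A *lower question* asks whether his value is the lowest in the interval. If it is, he is *rejected*.
- An *upper question* asks whether his value is the highest in the interval. If it is, he is *accepted*.

The interval is updated according to the answer. At the end, the procedure serves a feasible set that contains every accepted bidder and no rejected bidder.

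The next lemma is a form of the characterizations of Li (2017) and Ferraioli et al. (2021). We include a proof of the version that we need.

**Lemma 4.1.** *On a finite set of values, the allocation rule of any deterministic OSP mechanism is computed by a two-way procedure.*

*Proof.* The value profiles that reach a given node form a product set. Consider a node of bidder $i$ and a value of $i$ that can reach it. Call this value *losing* if $i$ is served in none of the profiles that reach the node with this value. Call it *winning* if he is served in all of them.

Suppose that two such values $v<v'$ take different actions at the node. Then $v$ is losing or $v'$ is winning. Otherwise there is a leaf where $v$ is served and pays some $\pi$, and a leaf where $v'$ is not served and pays some $\pi'$. The OSP condition for $v$ gives $v-\pi\ge-\pi'$, and for $v'$ it gives $-\pi'\ge v'-\pi$. Together these contradict $v<v'$.

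Applying this at the node where two plays separate shows that a bidder's allocation is monotone in his own value. So among the values that reach a node, those below a losing value are losing, and those above a winning value are winning.

The procedure follows the game, maintaining that every profile in the product of the intervals reaches the current node. If all values in the mover's interval take the same action, it advances to the next node. If not, the lowest value in the interval is losing or the highest is winning, and it asks the corresponding question. Every rejection and acceptance agrees with the final allocation. □

### 4.2 A Hard Environment

**Theorem 4.2.** *For all large $n$, there is an environment with $n$ identically distributed bidders in which every randomized OSP mechanism has ratio $\Omega(\psi(n))$.*

The feasible sets come from a tree of nested random sets. The choice of a child at depth $d$ can multiply the number of bidders at the $d$th scale of values by a factor $s$. To make this choice well, a procedure must know many such bidders and still be able to serve them. Upper questions find only a few, since everyone they find must be served. Lower questions find many, but they reject the bidders needed at the later scales. A telescoping sum shows that the procedure can afford this at only an $O(1/s)$ fraction of the depths.

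*Proof.* Let $s$ be a large even integer, and put
$$L=s^{10s},\qquad B=L^{2L},\qquad\mu_d=B^d,\qquad n=(BL)^{L+1}.$$
Then $\ln(2n+1)\le L^3$, and so $\ln\ln n\le30s\ln s$. We prove that the ratio is at least $s/1000$. For other values of $n$, take the largest $s$ that fits and add bidders who belong to no feasible set. Their values serve only as random coins.

**The values.** The possible values are $x_d=1/\mu_d$ for $d=1,\dots,L$, and $x_{L+1}=0$. Their distribution is given by
$$\Pr[v_i\ge x_d]=(BL)^{d-L-1}.$$
Let $R_d=\{i:v_i\ge x_d\}$ and $R_0=\emptyset$.

**The feasible sets.** We build a random tree of depth $L$ whose nodes are labeled by sets of bidders. The root holds all the bidders. A node of depth $d-1$ has $s^{2s\mu_d}$ children, and each child retains each member of its parent independently with probability $1/L$. A set is feasible if it is contained in a leaf. There are at most $s^{3s\mu_d}$ nodes of depth $d$. A node of depth $c$ has $\mu_dL^{d-c}$ members of $R_d$ in expectation.

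For each tree, fix a deterministic two-way procedure with the largest expected welfare. By Lemma 4.1, no randomized OSP mechanism does better.

**Marking.** For $1\le d\le L$, define two sets after step $t$ of the procedure.

- $T_d(t)$ consists of the bidders who have been asked the lower question about the value $x_{d+1}$. We put $T_0(t)=\emptyset$.
- $K_d(t)$ consists of the bidders who are known to be in $R_d$ and have not been rejected.

At all times $T_d\subseteq R_{d+1}$ and $T_{d-1}\subseteq T_d\cap R_d$, and every member of $T_d\setminus R_d$ is rejected. A step changes each of the sets $T_d$ and $K_d$ by at most one bidder.

A node $U$ of depth $d\ge1$, with parent $U'$, is *exceptional* at time $t$ if
$$|T_d(t)\cap U|<|T_d(t)\cap U'|/L-\mu_{d+1},\tag{3}$$
or if
$$|K_d(t)\cap U'|\le s^2\mu_d\quad\text{and}\quad|K_d(t)\cap U|\ge\mu_d.\tag{4}$$
No node is exceptional at time $0$. A non-root node is *marked* at the first time that it or one of its descendants is exceptional. In one extra step at the end, we take the first leaf that contains the served set. We mark this leaf and its non-root ancestors, if they are not yet marked. Given the tree, all marks are determined by the history of the procedure.

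**Claim 4.3.** *With probability at least $1-e^{-\sqrt B}$ over the tree and the values, all of the following hold.*

- *(a) Each node $U$ of depth $c$ satisfies $\frac12\mu_dL^{d-c}\le|U\cap R_d|\le2\mu_dL^{d-c}$ for $c<d\le L+1$. It also satisfies $|U\cap R_c|\le10s\mu_c$.*
- *(b) Some leaf contains at least $s\mu_d$ members of $R_d$ for every $d=1,\dots,L$.*
- *(c) For each $d\le L$, each node $U'$ of depth $d-1$ and each time $t$,*
$$|T_d(t)\cap R_d\cap U'|\le|T_d(t)\cap U'|/(BL)+\mu_d.$$
- *(d) When a node $U$ of depth $d$ is marked, at most $12\mu_d$ members of $U\cap R_d$ are not yet known to be in $R_d$.*

The proof is in Appendix A.2. Assume that (a)–(d) hold. By (b),
$$f(v)\ge\sum_{d=1}^L(x_d-x_{d+1})\,s\mu_d\ge sL/2.$$

Let $U_0,\dots,U_L$ be the path to the leaf chosen at the end. Let $\tau_d$ be the time at which $U_d$ is marked, so that $\tau_1\le\dots\le\tau_L$. Define
$$z_d=|K_d(\tau_d)\cap U_{d-1}|/\mu_d .$$

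**Claim 4.4.** $\sum_{d=1}^Lz_d\le11sL$.

*Proof.* Let $a_d=|T_d(\tau_d)\cap U_d|/\mu_{d+1}$ and $a_0=0$. A member of $K_d$ is either accepted or belongs to $T_d\cap R_d$. The subset $T_{d-1}\setminus R_{d-1}$ of $T_d\cap R_d$ is rejected. Thus, at time $\tau_d$,
$$|K_d\cap U_{d-1}|\le|\text{accepted}\cap R_d|+|T_d\cap R_d\cap U_{d-1}|-|T_{d-1}\cap U_{d-1}|+|R_{d-1}|.$$
We bound the four terms.

- All accepted bidders lie in $U_d$. By (a), the first term is at most $10s\mu_d$.
- The node $U_d$ was not exceptional one step before $\tau_d$. So $|T_d\cap U_{d-1}|/L\le(a_d+2)\mu_{d+1}$ at time $\tau_d$. By (c), the second term is at most $(a_d+3)\mu_d$.
- The set $T_{d-1}$ only grows, so the subtracted term is at least $a_{d-1}\mu_d$.
- By (a), $|R_{d-1}|\le2\mu_{d-1}L^{d-1}\le\mu_d$.

Hence $z_d\le a_d-a_{d-1}+10s+4$. Now sum over $d$, and use $a_L\le2L$, which follows from (a). □

The welfare is at most $\sum_{d=1}^L|\text{served}\cap R_d|/\mu_d$. By Claim 4.4, at most $11L/s$ depths have $z_d\ge s^2$. By (a), each of them contributes at most $10s$ to this sum.

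Now suppose $z_d<s^2$. One step before $\tau_d$, the first condition in (4) held and $U_d$ was not exceptional. Hence $|K_d(\tau_d)\cap U_d|\le\mu_d$. A served member of $R_d$ lies in $U_d$ and is never rejected. He is therefore either in $K_d(\tau_d)\cap U_d$ or among the bidders counted in (d). So such a depth contributes at most $13$.

The welfare is thus at most $123L$ whenever (a)–(d) hold. It is always at most $n$, and $ne^{-\sqrt B}\le1$, so its expectation over the tree and the values is at most $124L$.

By Markov's inequality, with probability more than $\frac12$ the tree is such that the expected welfare is at most $250L$. With probability at least $1-2e^{-\sqrt B}$, the tree is such that (b) has conditional probability at least $\frac12$, and then $\mathrm{OPT}\ge sL/4$. Some tree has both properties. □

Since $r\le n$ and $\log_2k\le n$, Theorem 3.7 is tight in each of its parameters. A guarantee for every value profile implies the same guarantee under any prior, so we also obtain the following.

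**Corollary 4.5.** *Prior-free randomized OSP mechanisms have worst-case ratio $\Omega(\log\log n/\log\log\log n)$ for downward-closed constraints.*

## 5. Future Work

We have shown that the optimal ratio of OSP mechanisms with known independent priors is $\Theta(\log\log n/\log\log\log n)$.

The main remaining question is whether the prior is needed. Our buy-back auction depends on it through a dynamic program. For prior-free randomized mechanisms, a gap remains between Corollary 4.5 and the $O(\log n/\log\log n)$ guarantee of ascending clocks.

A second question is how the optimal ratio depends on the amount that the auctioneer may pay to unserved bidders. A third is whether the marking argument of Section 4 can give a super-constant lower bound for combinatorial auctions with submodular or subadditive bidders. Ron and Schoepflin (2025) ask whether such a bound holds, and our construction does not provide one.

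## Appendix A. Deferred Proofs

### A.1 The Family of Witnesses

This proof adapts the minimal-fragment argument of Park and Pham (2024) and Bednorz et al. (2022). We restrict it to sets whose level sizes grow quickly, which forces the witnesses to have large feet.

**Proof of Claim 3.4.** The *profile* of a set $X$ is $(n_1,\dots,n_L)$, where $n_j=|X_j|$. Let $N_j=n_1+\dots+n_j$. Call a profile *steep* if $\sum_jn_jx_j>4H$ and every nonzero $n_j$ satisfies $n_j\ge3N_{j-1}$.

*Step 1: passing to a steep profile.* Let $J$ be admissible with $x(J)>6H$. Keep level $j$ if $|J_j|\ge4^{j-h}|J_h|$ for all $h<j$. Let $X$ be the union of the kept levels of $J$.

For each discarded level $j$, there is a kept level $h<j$ with $|J_j|<4^{j-h}|J_h|$. For this $h$ we have $x(J_j)<4^{h-j}x(J_h)$. Thus $x(J\setminus X)\le x(X)/3$, and $x(X)\ge\frac34x(J)>4H$. For a kept level $j$, we have $|X_{\le j-1}|\le|J_j|/3$. So $X$ has a steep profile.

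Admissible sets have at most $(32^L+1)^L=e^{O(L^2)}$ profiles. It therefore suffices to treat one steep profile at a time and take the union of the resulting families. Fix such a profile, and let $\mathcal X$ be the family of admissible sets that have it.

*Step 2: defining the witnesses.* Call a realization $Y$ *light* if $g(Y)\le2H$. This event has probability at least $\frac12$. Let $\theta_j=x_j$ for $j\le L$, and $\theta_{L+1}=0$. For $X\in\mathcal X$ and $Z\subseteq E$, put
$$D_j(X,Z)=\sum_{e\in X}\min\{x(e),\theta_j\}\,\big(\mathbf 1[e\notin Z]-\tfrac12\big).$$
For light $Y$, we have $D_1(X,Y)=x(X)/2-x(X\cap Y)>0$. Also $D_{L+1}(X,Y)=0$. Let $j(X,Y)$ be the least $j\ge1$ with $D_{j+1}(X,Y)\le0$. For this $j$,
$$0<D_j(X,Y)-D_{j+1}(X,Y)=(\theta_j-\theta_{j+1})\big(|X_{\le j}\setminus Y|-N_j/2\big).$$
So the *fragment* $X_{\le j}\setminus Y$ of $X$ has more than $N_j/2$ elements.

Given $X$ and a light $Y$, call $X'\in\mathcal X$ a *candidate* if its fragment is contained in $X$. The set $X$ itself is a candidate. Choose a candidate $X'$ that minimizes $j=j(X',Y)$, and subject to this minimizes the size $w$ of its fragment. Let $W\subseteq X$ be this fragment. Let $\mathcal W(Y)$ be the family of sets $W$ obtained as $X$ ranges over $\mathcal X$.

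Let $h\le j$ be the last level with $n_h>0$. Then $W\subseteq E_{\le h}$, and
$$|W_h|>N_h/2-N_{h-1}\ge n_h/3\ge N_{h-1}\ge|W_{\le h-1}|.$$
This gives parts 2 and 3 of the claim, for any light $Y$.

*Step 3: counting.* For each triple $(Z,j,w)$, fix a set $\hat X\in\mathcal X$ with
$$\hat X_{\le j}\subseteq Z,\qquad D_{j+1}(\hat X,Z)\le-w\,\theta_{j+1},$$
if such a set exists.

Suppose that $W,j,w$ arise from $X$ and $Y$ as in Step 2, and let $Z=Y\cup W$. The chosen candidate $X'$ satisfies both conditions, so $\hat X$ is defined. Removing $w$ elements from $Z$ raises $D_{j+1}$ by at most $w\theta_{j+1}$. Hence $D_{j+1}(\hat X,Y)\le0$, and $j(\hat X,Y)\le j$. The fragment of $\hat X$ is then contained in $Z\setminus Y=W\subseteq X$, so $\hat X$ is a candidate. By minimality its fragment equals $W$. In particular, $W\subseteq\hat X_{\le j}$.

Each triple $(Z,j,w)$ therefore comes from at most $2^{N_j}\le4^w$ pairs $(Y,W)$. Write $\Pr(\cdot)$ for the probability of a given realization of the thinned set. Since $W$ is disjoint from $Y$, we have $\Pr(Y)\,(p/L)^W\le\Pr(Z)$. Consequently
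$$\sum_{Y\text{ light}}\Pr(Y)\sum_{W\in\mathcal W(Y)}\Big(\frac p{4L}\Big)^W\le\sum_{j,w}\sum_Z\Pr(Z)\le L\cdot32^L.$$
For some light $Y$, the inner sum is at most $2L\cdot32^L$. We use this $\mathcal W(Y)$ for the profile. Summing over the profiles gives part 1. □

### A.2 The Probability Estimates

We use the standard bounds for a binomial variable $X$ with mean at most $\mu$:
$$\Pr[X\ge a]\le\Big(\frac{e\mu}a\Big)^a,\qquad\Pr[X\ge\mathbb EX+a]\le e^{-a^2/(2\mu+a)},\qquad\Pr[X\le\mathbb EX-a]\le e^{-a^2/(2\mu)}.$$
Recall that $\mu_{d+1}=B\mu_d$, that $\ln(2n+1)\le L^3$, and that $B$ exceeds every fixed power of $L$ for large $s$.

**Proof of Claim 4.3.** For (b), (c) and (d), we bound the probability that the statement fails while (a) holds. Each estimate below is at most $e^{-B/L^2}$. There are $O(L^2)$ of them, so their sum is less than $e^{-\sqrt B}$.

*(a)* For a node $U$ of depth $c$, the variable $|U\cap R_d|$ is binomial with mean $\mu_dL^{d-c}$. For $d>c$, a union bound over the nodes of depth $c$ gives failure probability at most $2s^{3s\mu_c}e^{-\mu_{c+1}/8}$. For $d=c\ge1$, it gives at most $s^{3s\mu_c}\big(e/(10s)\big)^{10s\mu_c}$.

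*(b)* Fix the values and reveal the tree one depth at a time. Suppose that we have reached a node $U'$ of depth $d-1$ that contains a set $Q$ of at most $2s\mu_{d-1}$ previously chosen bidders. By (a), $U'\cap R_d$ contains $s\mu_d$ disjoint groups of size $L/(2s)$.

A child contains $Q$ with probability $L^{-|Q|}$. Given this, it meets the groups independently, each with probability at least $1/(4s)$. So it contains $Q$ and meets every group with probability at least
$$L^{-2s\mu_{d-1}}(4s)^{-s\mu_d}\ge(5s)^{-s\mu_d}.$$
All $s^{2s\mu_d}$ children fail with probability at most $\exp(-(s/5)^{s\mu_d})$. Move to a successful child, add one of its members from each group to $Q$, and continue.

*(c)* Fix the tree. Given the history of the procedure, the values are independent, each restricted to its current interval. So a bidder who is asked the lower question about $x_{d+1}$ belongs to $R_d$ with conditional probability at most $1/(BL)$.

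By (a), at most $2L^2\mu_{d+1}$ members of $U'$ are asked this question. For any $q\le2L^2\mu_{d+1}$, the number of members of $R_d$ among the first $q$ of them is dominated by a binomial variable with mean $q/(BL)\le2L\mu_d$. A union bound over $q\le n$ and over $U'$ gives failure probability at most $n\,s^{3s\mu_{d-1}}e^{-\mu_d/(5L)}$.

*(d)* We first show that few nodes are ever exceptional, whatever the procedure does. Let $M=L^{L+6}$. Fix $d$, the values, and the tree down to depth $d-1$, all consistent with (a). The nodes of depth $d$ are then independent. If independent events have probabilities that sum to at most $\varepsilon$, then $M$ or more of them occur with probability at most $\varepsilon^M$.

Consider condition (3). The sets $T_d(t)$ are prefixes of some ordering of $R_{d+1}$. For a fixed ordering, the expected number of nodes of depth $d$ that satisfy (3) for some prefix is at most
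$$s^{3s\mu_d}(n+1)\,e^{-\mu_{d+1}/(4L)}\le e^{-\mu_{d+1}/(5L)}.$$
There are at most $n^{|R_{d+1}|}\le\exp(2\mu_{d+1}L^{L+4})$ orderings. So, except with probability $e^{-\mu_{d+1}}$, no ordering has $M$ such nodes.

Now consider condition (4). Only members of $R_d$ enter $K_d$, and each enters and leaves at most once. The sequence of changes to $K_d$ therefore has at most $(n+1)^{2|R_d|}\le\exp(4\mu_dL^{L+3})$ possibilities. For a fixed sequence, the expected number of nodes of depth $d$ that ever satisfy (4) is at most
$$s^{3s\mu_d}(2n+1)\,(es^2/L)^{\mu_d}\le e^{-\mu_d}.$$
So, except with probability $e^{-\mu_d}$, no sequence has $M$ such nodes.

Outside these failure events, at most $L(2LM+1)\le B$ nodes are ever marked.

Now fix the tree, and list the marked nodes in order of marking, breaking ties in a fixed way. Let $U$ be the $q$th node on the list, and let $d$ be its depth. Condition on the history up to its marking and on the set $R_{d+1}$. The values are still independent. A bidder who is not yet known to be in $R_d$ belongs to it with probability at most $1/(BL)$ if he is in $R_{d+1}$, and with probability zero otherwise.

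Suppose that $|U\cap R_{d+1}|\le2L\mu_{d+1}$, as (a) requires. Then the number of bidders counted in (d) is dominated by a binomial variable with mean at most $2\mu_d$. It exceeds $12\mu_d$ with probability at most $(e/6)^{12\mu_d}\le e^{-B}$. A union bound over $q\le B$ completes the proof. □
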